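\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{defn}[theo]{Definition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{ex}[theo]{Example}
\newtheorem{problem}[theo]{Open Problem}
\newcommand{\Pf}{\noindent{\bf Proof:} }
\newcommand{\QED}{\hfill$\square$\medbreak}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\CBA}{{\rm CBA}}
\newcommand{\CAT}{{\rm CAT}}

\begin{document}
\title{The Hopf Conjecture for Spaces with Curvature Bounded Above}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a compact, geodesically complete $\CBA(\kappa)$ space without conjugate points whose fundamental group has polynomial growth is isometric to a flat Riemannian manifold. The space is not assumed to be a manifold or a polyhedron, to have constant local dimension, or to have nonbranching geodesics. For smooth tori this is the Hopf conjecture, proved by Burago and Ivanov.

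We close with the opposite extreme, where conjugate points occur as early as the curvature bound allows. There rigidity fails: every closed smooth manifold of dimension at least two carries a $\CAT(1)$ metric, with curvature at least $-1$, which has positive spherical rank in the sense of Shankar and Sormani.
\end{abstract}

\section*{Introduction}

A Riemannian manifold of nonpositive curvature has no conjugate points. The converse is false \cite{Gu}, and a recent preprint gives a closed manifold without conjugate points which has no nonpositively curved metric at all \cite{OAI}. On a torus, however, the two conditions agree, and both force the metric to be flat. E.~Hopf proved this in dimension two \cite{Ho}. The general case, known as the Hopf conjecture, was settled by Burago and Ivanov \cite{BI}. Their proof averages a quadratic form over the unit tangent bundle, using the invariance of the Liouville measure under the geodesic flow.
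\smallskip

The question makes sense without any smoothness. Conjugate points in metric spaces were introduced by Rinow \cite{Ri}, were used by Alexander and Bishop \cite{AB}, and were developed for general geodesic spaces by Shankar and Sormani \cite{SS}. The main applications have been to $\CBA(\kappa)$ spaces, that is, to locally $\CAT(\kappa)$ spaces. Even when such a space is compact and geodesically complete, its dimension may vary from point to point, its singular points may be dense, and it need not be locally conical. We refer to Lytchak and Nagano \cite{LN} for the structure theory. Geodesics branch, so a direction does not determine a geodesic, and the averaging argument cannot begin.
\smallskip

The closest earlier work is that of Lebedeva on polyhedra with smooth Riemannian simplices \cite{Le1,Le2}. She proved that a compact polyhedral space without boundary and without conjugate points, whose fundamental group has polynomial growth, is covered by a flat torus. She assumes no curvature bound, but her work depends on the triangulation. Our main result requires no structure beyond the metric (Theorem~\ref{main}):

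\medskip
{\em A compact, geodesically complete $\CBA(\kappa)$ space without conjugate points whose fundamental group has polynomial growth is isometric to a flat Riemannian manifold.}
\medskip

\noindent In particular, {\em a $\CBA(\kappa)$ metric without conjugate points on a torus is flat} (Corollary~\ref{torus}).
\smallskip

In Section~\ref{sconj} we recall the definitions and show that the absence of conjugate points is equivalent to the uniqueness of geodesics in the universal cover. Section~\ref{sdir} reviews spaces of directions. In Sections~\ref{saxes} and~\ref{scal} we adapt two tools from the smooth theory: Busemann's axes, and the equivariant Lipschitz functions which calibrate them. We find that the fundamental group is virtually $\Z^n$ and that no geodesic can branch off an axis.
\smallskip

Section~\ref{ssing} contains the main new step (Theorem~\ref{round}): {\em every space of directions is the round sphere $\Sph^{n-1}$.} We construct an odd map from the dual unit sphere of the stable norm into the spherical factor of the space of directions. We then construct an odd map from the whole space of directions back to the dual sphere. The theorem follows from two applications of the Borsuk--Ulam theorem.
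\smallskip

In Section~\ref{sriem} we deduce that the distance comes from a continuous Riemannian metric. There is still no geodesic equation, and geodesics might still branch. Nevertheless, in Section~\ref{sliou} we show that the geodesic flow is defined almost everywhere and preserves the Liouville measure. In Section~\ref{shopf} we finish with the averaging argument of Burago and Ivanov.
\smallskip

Section~\ref{srank} is independent of the rest. Shankar, Spatzier and Wilking proved that a closed smooth manifold with $\sec\le1$ is locally symmetric if every geodesic of length $\pi$ has conjugate endpoints \cite{SSW}. Shankar and Sormani asked for a classification of the $\CBA(1)$ spaces with this property, which is called positive spherical rank \cite[Section 12]{SS}. With their definition, no topological restriction survives, even under a lower curvature bound (Theorem~\ref{flex}): {\em every closed smooth manifold of dimension at least two has a $\CAT(1)$ metric with curvature at least $-1$ and positive spherical rank.} Some remaining questions are stated in Problems~\ref{pcont} and~\ref{pone}.

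\section{Spaces without Conjugate Points}\label{sconj}

We use the terminology of \cite{SS}. A \emph{geodesic} is a locally minimizing curve of constant speed. A \emph{geodesic space} is a complete metric space in which any two points are joined by a minimizing geodesic. It is $\CBA(\kappa)$ if it is locally $\CAT(\kappa)$, and it is \emph{geodesically complete} if every geodesic extends to one defined on $\R$. \emph{Lines} and \emph{rays} are isometric embeddings of $\R$ and $[0,\infty)$. Geodesics defined on $[0,1]$ \emph{converge} if they converge uniformly and their lengths $L(\gamma)$ converge.

\begin{defn}[Shankar--Sormani]\label{defconj}
Let $\gamma$ be a geodesic from $p$ to $q$. Its endpoints are
\begin{itemize}
\item[(i)] \emph{symmetric conjugate} if there are geodesics $\sigma_j\ne\tau_j$, both converging to $\gamma$, such that $\sigma_j$ and $\tau_j$ have the same endpoints;
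\item[(ii)] \emph{unreachable conjugate} if there are $p_j\to p$ and $q_j\to q$ such that no sequence of geodesics from $p_j$ to $q_j$ converges to $\gamma$;
\item[(iii)] \emph{ultimate conjugate} if (i) or (ii) holds.
\end{itemize}
A space is \emph{without conjugate points} if no geodesic has ultimate conjugate endpoints.
\end{defn}

On a smooth Riemannian manifold this is the usual notion.

Let $X$ be a compact $\CBA(\kappa)$ space and let $Y$ be its universal cover, a proper geodesic space. After rescaling we may assume $\kappa=1$. Fix $\rho\in(0,1/100)$ such that every closed ball of radius $10\rho$ in $Y$ is convex, is $\CAT(1)$, and projects isometrically to $X$. Geodesics of length at most $\rho$ are minimizing. So, by the Arzel\`a--Ascoli theorem, geodesics of bounded length starting in a bounded set subconverge to a geodesic.

The next proposition is a form of the Cartan--Hadamard theorem (cf.\ \cite{Ri,AB}). We include a proof adapted to Definition~\ref{defconj}.

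\begin{prop}\label{CH}
The space $X$ is without conjugate points if and only if any two points of $Y$ are joined by exactly one geodesic. In that case all geodesics in $Y$ are minimizing and depend continuously on their endpoints.
\end{prop}

\Pf By lifting convergent sequences of geodesics, we see that $X$ is without conjugate points if and only if $Y$ is. If geodesics in $Y$ are unique, then they are minimizing, and they vary continuously by Arzel\`a--Ascoli. So neither (i) nor (ii) can occur.

Conversely, assume that $Y$ is without conjugate points. Fix $p\in Y$ and let $G$ be the space of geodesics $\gamma:[0,1]\to Y$ with $\gamma(0)=p$. The sets $\{L\le R\}\subset G$ are compact. The endpoint map $e:G\to Y$ is locally injective because (i) never holds, and it is open because (ii) never holds. Thus $e$ is a local homeomorphism.

Let $\gamma_0\in G$ be the constant geodesic. The initial segments of any $\gamma\in G$ form a path from $\gamma_0$ to $\gamma$, and this path is the lift of $\gamma$ through $e$. Give $G$ the length metric for which $e$ is a local isometry. A minimizing geodesic in $G$ from $\gamma_0$ to $\gamma$ projects to a geodesic of $Y$, which must be $\gamma$ by the uniqueness of lifts. Hence $d(\gamma_0,\gamma)=L(\gamma)$ whenever such a minimizing geodesic exists.

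Let $R>0$ be the supremum of the radii of compact closed balls about $\gamma_0$, and suppose $R<\infty$. Every point of the open $R$-ball is joined to $\gamma_0$ by a minimizing geodesic, so this ball lies in $\{L\le R\}$. Its closure, the closed $R$-ball, is therefore compact. By local compactness a larger ball is compact too, which is a contradiction. So $G$ is complete, and $e$ is a covering map \cite[I.3.28]{BH}. Since $Y$ is simply connected, $e$ is bijective.
\QED

\emph{From here through the proof of Theorem~\ref{main}, $X$ is a compact, geodesically complete $\CBA(1)$ space without conjugate points, and $X$ is not a point.} Thus every unit speed geodesic of $Y$ extends to a line.

\section{Reviewing Spaces of Directions}\label{sdir}

Let $\Sigma_x$ be the space of directions at $x\in Y$, with the angle metric, and let $T_x$ be the Euclidean cone over it. We write $\log_xy\in T_x$ for the initial velocity of the geodesic $[0,1]\to Y$ from $x$ to $y$. Two directions are \emph{antipodes} if their angle is $\pi$. We use the following standard facts; see \cite[II.3]{BH}, \cite[Section 4.5]{BBI} and \cite[Sections 3--5]{LN}.
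\begin{itemize}
\item[(A1)] $\Sigma_x$ is compact, geodesically complete and $\CAT(1)$. Every direction is the direction of a ray, and so has an antipode.
\item[(A2)] Two geodesics leaving $x$ in antipodal directions form a geodesic.
\item[(A3)] If $0<d(x,p)<10\rho$ and $c$ is a unit speed geodesic from $x$, then the right derivative of $d(p,c(t))$ at $0$ is $-\cos\angle(\log_xp,c'(0))$.
\item[(A4)] The angle $\angle_x(p,q)$ is upper semicontinuous in $(x,p,q)$ and continuous in $(p,q)$. The map $\log_x$ is $2$-Lipschitz on $B(x,10\rho)$.
\end{itemize}

Let $\R^k$ be the maximal Euclidean factor of the $\CAT(0)$ cone $T_x$ \cite[II.6.15]{BH}, and let $S_x$ be its unit sphere. Then $\Sigma_x$ is a spherical join
\[
\Sigma_x=S_x*\Sigma'_x,\qquad S_x=\Sph^{k-1},
\]
where either factor may be empty. For $v\in S_x$ and $u\in\Sigma_x$ we have
\begin{equation}\label{pole}
\angle(v,u)+\angle(u,-v)=\pi .
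\end{equation}

\begin{lemma}\label{antipode}
A direction with exactly one antipode belongs to $S_x$.
\end{lemma}

\Pf Let $\bar v$ be the only antipode of $v$. If $0<\angle(v,u)<\pi$, extend the geodesic from $v$ to $u$ to length $\pi$. The extension is minimizing, since $\Sigma_x$ is $\CAT(1)$, so it ends at $\bar v$. Thus $\angle(v,u)+\angle(u,\bar v)=\pi$ for all $u$. This says that the two Busemann functions of the line in $T_x$ through $v$ and $\bar v$ add up to zero. So $T_x$ is a union of lines parallel to this one, and the line splits off as a factor \cite[II.2.14]{BH}.
\QED

\section{Axes \`a la Busemann}\label{saxes}

An \emph{axis} of a deck transformation $g$ is a line $\sigma$ such that $g\sigma(t)=\sigma(t+\ell)$ for some $\ell>0$ and all $t$. The maximum argument in the next lemma goes back to Busemann \cite{Bu}; see also \cite{CS}. It does not require unique extension of geodesics, and this is what gives the last assertion.

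\begin{lemma}\label{axes}
Let $g\ne1$ be a deck transformation whose centralizer has finite index in $\pi_1(X)$. Then $\|g\|:=d(x,gx)$ does not depend on $x$, and for every $x$ there is a unique axis $\sigma$ of $g$ with $\sigma(0)=x$. Moreover $\sigma'(0)\in S_x$, and $\sigma|_{[0,\infty)}$ is the only ray with direction $\sigma'(0)$.
\end{lemma}

\Pf The function $d(x,gx)$ is invariant under the centralizer, which acts cocompactly. So it attains a maximum $\ell>0$, say at $x$. Let $\sigma$ be any line with $\sigma(0)=x$ and $\sigma(\ell)=gx$. For $t>0$ and $y=\sigma(-t)$,
\[
\ell+t=d(y,gx)\le d(y,gy)+d(gy,gx)\le\ell+t .
\]
Equality holds throughout, so $gy=\sigma(\ell-t)$ by the uniqueness of geodesics. The same argument for $g^{-1}$ gives $g^{-1}\sigma(\ell+t)=\sigma(t)$. Thus $\sigma$ is an axis.

For any $z\in Y$ and $k\ge1$ we now have
\[
k\ell=d(x,g^kx)\le2d(x,z)+k\,d(z,gz).
\]
Hence $d(z,gz)=\ell$, and the first paragraph applies at every point. So every line containing a segment $[z,gz]$ is an axis. It is the union of the translates of that segment, and is therefore unique.

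If $c$ is a ray with direction $\sigma'(0)$, then $\sigma|_{(-\infty,0]}$ followed by $c$ is a line by (A2). It contains $[g^{-1}x,x]$, so it is $\sigma$. Likewise, a ray whose direction is an antipode of $\sigma'(0)$ forms a line with $\sigma|_{[0,\infty)}$, so it is the negative half of $\sigma$. Thus $\sigma'(0)$ has only one antipode, and Lemma~\ref{antipode} applies.
\QED

\emph{From now on we also assume that $\pi_1(X)$ has polynomial growth.}

\begin{coro}\label{abelian}
The group $\pi_1(X)$ has a subgroup $\Lambda\cong\Z^n$ of finite index, with $n\ge1$.
\end{coro}

\Pf By Gromov's theorem \cite{Gr} there is a nilpotent subgroup $\Lambda$ of finite index, which we may take to be torsion free. If it is not abelian, it contains a central commutator $z=[a,b]\neq1$. Then $z^{k^2}=[a^k,b^k]$ moves a given point a distance $O(k)$, while by Lemma~\ref{axes} this distance is $k^2\|z\|$. So $\Lambda$ is abelian. It is nontrivial because $Y$ contains a line.
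\QED

We write $\Lambda$ additively and put $V=\Lambda\otimes\R$. With $\|0\|=0$, the function $\|g\|$ is subadditive and homogeneous, and it is comparable to the word length. So it extends to a norm on $V$, the \emph{stable norm}. Let $S^*\subset V^*$ be the unit sphere of the dual norm. Fix $o\in Y$ and $D>0$ such that every point of $Y$ is within $D$ of the orbit $\Lambda o$.

\section{Calibrations}\label{scal}

The functions in this section play the role of Busemann functions. For their use on smooth tori see \cite{Ba,BI,He}.

\begin{defn}
For $\xi\in S^*$, a \emph{$\xi$-function} is a $1$-Lipschitz function $b:Y\to\R$ such that
\[
b(gx)=b(x)+\xi(g)\qquad\text{for all }g\in\Lambda,\ x\in Y.
\]
If $c$ is a unit speed geodesic, the function $t-b(c(t))$ is nondecreasing. Its total increase is the \emph{defect} of $c$ for $b$. We say that $b$ \emph{calibrates} $c$ if the defect is zero.
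\end{defn}

There is always a $\xi$-function, namely
\[
b_\xi(x)=\inf_{g\in\Lambda}\big(\xi(g)+d(go,x)\big).
\]
It is finite, with $b_\xi(o)=0$, because $\xi(g)+\|g\|\ge0$.

\begin{lemma}\label{lines}
Let $x\in Y$ and let $w\in V$ with $\|w\|=1$. There is a line $\sigma$ with $\sigma(0)=x$ which is a limit of axes through $x$, and which is calibrated by every $\xi$-function with $\xi(w)=1$.
\end{lemma}

\Pf By the recurrence of linear flows on $V/\Lambda$, there are $t_j\to\infty$ and $g_j\in\Lambda$ with $\epsilon_j=\|g_j-t_jw\|\to0$. Let $\sigma_j$ be the axis of $g_j$ through $x$. If $\xi(w)=1$, the defect of $\sigma_j$ on $[-\|g_j\|,\|g_j\|]$ for any $\xi$-function is
\[
2\big(\|g_j\|-\xi(g_j)\big)\le4\epsilon_j .
\]
Take $\sigma$ to be a subsequential limit of the $\sigma_j$.
\QED

\begin{prop}\label{cal}
The following statements hold.
\begin{itemize}
\item[(i)] For $\xi\in S^*$ and $x\in Y$ there is a direction $v_\xi(x)\in S_x$ such that
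\begin{equation}\label{db}
(b_\xi\circ c)'(0+)=\cos\angle(v_\xi(x),c'(0))
\end{equation}
for every unit speed geodesic $c$ from $x$. It is a limit of directions of axes through $x$, and it is the direction of every line through $x$ calibrated by $b_\xi$.
\item[(ii)] Every $\xi$-function differs from $b_\xi$ by a constant.
\item[(iii)] If $\|w\|=1$, there is exactly one $\xi\in S^*$ with $\xi(w)=1$.
\item[(iv)] The maps $\xi\mapsto b_\xi$ and $\xi\mapsto v_\xi(x)$ are odd and continuous, the first for locally uniform convergence.
\end{itemize}
\end{prop}

\Pf Given $\xi$, choose a unit vector $w$ with $\xi(w)=1$. Let $\sigma$ be the line of Lemma~\ref{lines} and put $v=\sigma'(0)$. By (A4), $v$ is a limit of directions of axes. So $v\in S_x$ by Lemma~\ref{axes}, and the backward direction of $\sigma$ is $-v$. Any $1$-Lipschitz function $b$ calibrating $\sigma$ satisfies
\[
\rho-d(\sigma(\rho),z)\le b(z)-b(x)\le d(\sigma(-\rho),z)-\rho .
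\]
Both bounds vanish at $z=x$. By (A3) and (\ref{pole}), both have right derivative $\cos\angle(v,c'(0))$ along $c$. Hence so does $b$. This proves (i), since $v$ is the only direction in which the derivative is $1$.

Now suppose $\eta\in S^*$ also satisfies $\eta(w)=1$, and let $b$ be any $\eta$-function. At every $x$, the argument above applies to $b$ and $b_\xi$ with the same line. So the Lipschitz function $b-b_\xi$ has zero right derivative everywhere along every geodesic. It is therefore constant, and $\eta=\xi$. This proves (ii) and (iii).

By (ii) we have $b_{-\xi}=-b_\xi$, and hence $v_{-\xi}=-v_\xi$. If $\xi_j\to\xi$, every subsequential limit of $b_{\xi_j}$ is a $\xi$-function vanishing at $o$, so it equals $b_\xi$. Lines through $x$ calibrated by $b_{\xi_j}$ then subconverge to lines calibrated by $b_\xi$. By (i) and (A4), $v_{\xi_j}(x)\to v_\xi(x)$.
\QED

\section{Removing the Singularities}\label{ssing}

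So far we have information only about limits of axes. A priori these might fill just a small part of $\Sigma_x$. The next lemma applies to every direction.

\begin{lemma}\label{theta}
For every $x\in Y$ there is a continuous map $\Theta:\Sigma_x\to S^*$ such that $\Theta(u')=-\Theta(u)$ whenever $u$ and $u'$ are antipodes.
\end{lemma}

\Pf We first claim that every line $\tau$ has defect at most $4D$ for some $b_\xi$. Given $j$, choose $g,h\in\Lambda$ with $go$ within $D$ of $\tau(-j)$ and $ho$ within $D$ of $\tau(j)$. Choose $\xi_j\in S^*$ with $\xi_j(h-g)=\|h-g\|=d(go,ho)$. Then
\[
b_{\xi_j}(\tau(j))-b_{\xi_j}(\tau(-j))\ge d(go,ho)-2D\ge2j-4D .
\]
So the defect of $\tau|_{[-j,j]}$ for $b_{\xi_j}$ is at most $4D$. By Proposition~\ref{cal}(iv), any subsequential limit $\xi$ of the $\xi_j$ proves the claim.

We next claim that a ray $c$ has finite defect for at most one $b_\xi$. Choose $g_j\in\Lambda$ with $d(c(j),g_jo)\le D$. Then $\|g_j\|=j+O(1)$, so $g_j/j$ subconverges to a unit vector $w$. If $c$ has finite defect for $b_\xi$, then $\xi(g_j)=b_\xi(g_jo)=j+O(1)$, and so $\xi(w)=1$. This determines $\xi$ by Proposition~\ref{cal}(iii).

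Every ray $c$ extends to a line. Hence there is exactly one $\xi_c\in S^*$ for which $c$ has finite defect, and this defect is at most $4D$.

Suppose that two rays $c$ and $\bar c$ leave $x$ in antipodal directions. They form a line, so the first claim and the identity $b_{-\xi}=-b_\xi$ give $\xi_{\bar c}=-\xi_c$. Keeping $\bar c$ fixed, we see that $\xi_c$ depends only on the direction of $c$. Thus $\Theta(c'(0))=\xi_c$ is well defined and reverses sign on antipodes.

For continuity, let $u_j\to u$ and let $c_j$ be a ray with direction $u_j$. Pass to any subsequence along which $c_j\to c$ and $\Theta(u_j)\to\xi$. The ray $c$ has direction $u$ by (A4), and it has defect at most $4D$ for $b_\xi$. So $\xi=\Theta(u)$.
\QED

\begin{theo}\label{round}
For every $x\in Y$, the space $\Sigma_x$ is isometric to $\Sph^{n-1}$, and the directions of axes of elements of $\Lambda$ are dense in it.
\end{theo}

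\Pf Radial projection gives an odd homeomorphism from $S^*$ to $\Sph^{n-1}$. Write $S_x=\Sph^{k-1}$. The map $\xi\mapsto v_\xi(x)$ from $S^*$ to $S_x$ is odd and continuous, so $k\ge n$ by the Borsuk--Ulam theorem.

On the other hand, $\Sigma_x$ contains no isometric copy of $\Sph^n$. Otherwise $\Theta$ would restrict to an odd continuous map $\Sph^n\to S^*$, again contrary to Borsuk--Ulam. Hence $k=n$.

Suppose $\Sigma'_x$ contains a direction $u$, and let $u'$ be an antipode of $u$. In the join $S_x*\Sigma'_x$, every direction outside $\Sigma'_x$ makes an angle less than $\pi$ with $u$. So $u'\in\Sigma'_x$, and $S_x*\{u,u'\}$ is a copy of $\Sph^n$. This is impossible, so $\Sigma_x=S_x$.

Finally, an odd continuous map between spheres of the same dimension is onto. So every direction is some $v_\xi(x)$, and density follows from Proposition~\ref{cal}(i).
\QED

\section{The Riemannian Structure}\label{sriem}

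Each $T_x$ is now a Euclidean space of dimension $n$. Riemannian structures on the regular parts of geodesically complete $\CBA(\kappa)$ spaces are well known; see \cite[Theorem 1.3]{LN} and the work of Otsu and Tanoue discussed there. We give a direct proof in our case, because we also need the functions $b_\xi$ to be $C^1$.

\begin{lemma}\label{angles}
The function $\langle\log_xp,\log_xq\rangle$ is continuous in $(x,p,q)$.
\end{lemma}

\Pf Let $(x_j,p_j,q_j)\to(x,p,q)$. We may assume $p\ne x\ne q$. Extend $[p_j,x_j]$ a unit distance beyond $x_j$ to a point $p'_j$, and pass to a subsequence with $p'_j\to p'$. Then
\[
\angle_{x_j}(p_j,q_j)+\angle_{x_j}(q_j,p'_j)\ge\pi=\angle_x(p,q)+\angle_x(q,p'),
\]
where the equality holds because $\Sigma_x$ is round. Both terms on the left are upper semicontinuous, so both converge to the corresponding terms on the right.
\QED

\begin{defn}
A locally Lipschitz function $h$ on an open set $U\subset Y$ is \emph{regular} if there are vectors $\nabla h(y)\in T_y$ such that $(h\circ c)'(0+)=\langle\nabla h(y),c'(0)\rangle$ for every geodesic $c$ from $y\in U$, and such that $\langle\nabla h(y),\log_yq\rangle$ is continuous on $U\times Y$.
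\end{defn}

By (A3) and Lemma~\ref{angles}, the function $h_p=-\frac12d(p,\cdot)^2$ is regular on $B(p,10\rho)$, with $\nabla h_p(y)=\log_yp$.

The function $b_\xi$ is also regular, with gradient $v_\xi$. Indeed, let $y_j\to y$ and let $\sigma_j$ be a calibrated line with $\sigma_j(0)=y_j$. These lines subconverge to a calibrated line $\sigma$ through $y$. Since $v_\xi(y_j)=\log_{y_j}\sigma_j(1)$ and $v_\xi(y)=\log_y\sigma(1)$, Lemma~\ref{angles} gives the required continuity.

\begin{prop}\label{C1}
The space $Y$ is an $n$-dimensional $C^1$ manifold with tangent spaces $T_x$, on which every regular function is $C^1$. The inner products on the $T_x$ form a continuous Riemannian metric whose distance is $d$.
\end{prop}

\Pf Let $h$ be regular near $x$. For distinct $y,z$ near $x$, extend $[y,z]$ beyond $z$ to a point $q$ with $d(y,q)=1$. At a point $y'$ of $[y,z]$, the derivative of $h$ along the segment is $\langle\nabla h(y'),\log_{y'}q\rangle/d(y',q)$. Let $\theta(q)\in T_x$ be the unit vector pointing to $q$. Integrating and using uniform continuity, we get
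\begin{equation}\label{taylor}
h(z)-h(y)=d(y,z)\big(\langle\nabla h(x),\theta(q)\rangle+o(1)\big)\qquad\text{as }y,z\to x .
\end{equation}
In particular,
\begin{equation}\label{diff}
h(z)-h(x)=\langle\nabla h(x),\log_xz\rangle+o(d(x,z)).
\end{equation}

Identify $T_x$ with $\R^n$ by an orthonormal basis $e_i$. Choose $p_i$ with $\log_xp_i=\rho e_i$, and put $F=\rho^{-1}(h_{p_1},\dots,h_{p_n})$. By (\ref{taylor}),
\[
F(z)-F(y)=d(y,z)\big(\theta(q)+o(1)\big).
\]
So $F$ is bi-Lipschitz on small balls about $x$, with constants tending to $1$ as the balls shrink.

The map $F$ is also open near $x$. Indeed, for $y$ near $x$ and any unit vector $\theta$, some geodesic from $y$ moves $F$ with velocity within $1/2$ of $\theta$. Hence, for $a\in\R^n$, the function $|F-a|$ has no positive local minimum near $x$. If $a$ is close enough to $F(y)$, its minimum on a small closed ball about $y$ is attained in the interior, and is therefore zero.

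Thus $F$ is a chart. The vectors $\nabla F_i(y)$ have a continuous Gram matrix, so they form a basis of $T_y$ for $y$ near $x$. If $h$ is regular, then $\nabla h=\sum a_i\nabla F_i$ with continuous coefficients $a_i$. By (\ref{diff}), applied at $y$ to $h$ and to the $F_i$, the function $h\circ F^{-1}$ is differentiable at $F(y)$ with partial derivatives $a_i(y)$. So regular functions are $C^1$ in these charts, and in particular the transition maps are $C^1$.

The maps $v\mapsto(\langle\nabla F_i(y),v\rangle)_i$ identify $T_y$ with the tangent space at $y$. The metric tensor is the inverse of the Gram matrix, so it is continuous. Near any point $x$, the chart centered at $x$ distorts both $d$ and the Riemannian metric by factors arbitrarily close to $1$. Hence the two length metrics agree.
\QED

Isometries preserve regular functions, so this structure descends to the compact space $\bar X=Y/\Lambda$.

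\section{Liouville's Theorem}\label{sliou}

Let $\mathcal D=\{v\in T\bar X:|v|<\rho\}$. Let $m$ be the \emph{Liouville measure} on $\mathcal D$, given by the Riemannian volume on the base and Lebesgue measure on the fibers. Invariant measures of this kind have been studied for polyhedra in \cite{BB,Le1} and under lower curvature bounds in \cite{KLP}. Our proof is a low regularity version of the classical argument with generating functions.

\begin{lemma}\label{unique}
For every $x\in\bar X$, almost every $v\in T_x$ with $|v|<\rho$ is the initial velocity of exactly one geodesic $\sigma_v:[0,1]\to\bar X$.
\end{lemma}

\Pf The map $\log_x:B(x,\rho)\to\{|v|<\rho\}$ is Lipschitz and onto. Consider the set where it is not differentiable or has a singular differential. By Rademacher's theorem and the area formula, the image of this set has measure zero.

Let $v$ lie outside this image, and suppose that it has two preimages $y\ne y'$. By Brouwer's theorem, a continuous map with an invertible differential at a point sends each neighborhood of that point onto a neighborhood of its image. Applying this to disjoint neighborhoods of $y$ and $y'$, we see that all vectors near $v$ have at least two preimages. But vectors tangent to axes are dense by Theorem~\ref{round}, and they have only one preimage by Lemma~\ref{axes}.
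\QED

\begin{prop}\label{liouville}
For each $t\in[0,1]$, the almost everywhere defined map $\phi_t(v)=\sigma_v'(t)$ of $\mathcal D$ preserves $m$.
\end{prop}

\Pf Let $P=\{(x,y)\in\bar X\times\bar X:d(x,y)<\rho\}$, and define the continuous map $\Phi:P\to\mathcal D$ by $\Phi(x,y)=\log_xy$. Let $J(x,y)\ge0$ be the Jacobian of $\log_x$ at $y$, and put
\[
\mu=J(x,y)\,d{\rm vol}(x)\,d{\rm vol}(y).
\]
By the area formula and Lemma~\ref{unique}, $\Phi$ is an isomorphism from $(P,\mu)$ to $(\mathcal D,m)$, up to null sets.

We claim that $\mu$ is invariant under the swap $s(x,y)=(y,x)$. Put $E=\frac12d(x,y)^2$ and use local coordinates in each factor. By Proposition~\ref{C1},
\[
\frac{\partial E}{\partial x^i}=-\sum_jg_{ij}(x)(\log_xy)^j .
\]
This function is continuous. By (A4) it is locally Lipschitz in $y$, locally uniformly in $x$. The same holds with $x$ and $y$ exchanged. Therefore the iterated derivatives $\partial_{y^k}\partial_{x^i}E$ and $\partial_{x^i}\partial_{y^k}E$ exist almost everywhere, and both represent the mixed distributional derivative of $E$. So they agree almost everywhere. It follows that
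\[
J(x,y)=\frac{|\det(\partial_{y^k}\partial_{x^i}E)|}{\sqrt{\det g(x)\,\det g(y)}}=J(y,x)
\]
almost everywhere, which proves the claim.

Now $\Phi\circ s\circ\Phi^{-1}=-\phi_1$, and $v\mapsto-v$ preserves $m$. Hence $\phi_1$ preserves $m$. It also preserves $|v|$. For $0<t<1$ the result follows by scaling, since $\phi_t(v)=t^{-1}\phi_1(tv)$.
\QED

\section{The Hopf Conjecture}\label{shopf}

\begin{theo}\label{main}
Let $X$ be a compact, geodesically complete $\CBA(\kappa)$ space without conjugate points. If $\pi_1(X)$ has polynomial growth, then $X$ is isometric to a flat Riemannian manifold.
\end{theo}

The use of John's ellipsoid and of averaging in the following proof is due to Burago and Ivanov \cite{BI}.
\medskip

\Pf We may assume that $X$ is not a point, so that the previous sections apply. Apply John's theorem \cite{Jo} to the ellipsoid of maximal volume inside the unit ball of the stable norm. It gives $\xi_1,\dots,\xi_N\in S^*$ and $\lambda_i>0$ such that
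\[
\sum\lambda_i=n,\qquad\sum\lambda_i\,\xi_i(w)^2\ge\|w\|^2\quad\text{for all }w\in V .
\]
Define $A:V\to\R^N$ and $B:Y\to\R^N$ by
\[
A(w)=\big(\sqrt{\lambda_i}\,\xi_i(w)\big)_i,\qquad B(y)=\big(\sqrt{\lambda_i}\,b_{\xi_i}(y)\big)_i .
\]
Then $W=A(V)$ is an $n$-dimensional subspace. The map $B$ is $C^1$ and $\sqrt n$-Lipschitz, with $B(o)=0$ and $B(gy)=B(y)+A(g)$. We will show that $B$ is an isometry onto $W$.

We have $|A(h-g)|\ge\|h-g\|=d(go,ho)$, and every point is within $D$ of $\Lambda o$. So there is a constant $C$ such that
\begin{equation}\label{coarse}
|B(z)-B(y)|\ge d(y,z)-C,\qquad{\rm dist}\big(B(z)-B(y),W\big)\le C
\end{equation}
for all $y,z\in Y$.

The differential $dB$ descends to $T\bar X$, and $|dB(v)|^2=\sum\lambda_i\langle v_{\xi_i},v\rangle^2$. Since the $v_{\xi_i}$ are unit vectors and $\sum\lambda_i=n$, integration over each fiber gives
\[
\int_{\mathcal D}|dB(v)|^2\,dm=\int_{\mathcal D}|v|^2\,dm .
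\]
Let $\Delta(v)=\int_0^1dB(\phi_tv)\,dt$ be the increment of $B$ along a lift of $\sigma_v$. By the Cauchy--Schwarz inequality and Proposition~\ref{liouville},
\begin{equation}\label{upper}
\int_{\mathcal D}|\Delta|^2\,dm\le\int_{\mathcal D}|v|^2\,dm .
\end{equation}

For almost every $v$, all the iterates $v_j=\phi_1^{\,j}(v)$ are defined. By (A2), the segments $\sigma_{v_0},\dots,\sigma_{v_{k-1}}$ form a geodesic of length $k|v|$, and its lift to $Y$ is minimizing. So by (\ref{coarse}) the averages $\Delta_k=\frac1k\sum_{j<k}\Delta\circ\phi_1^{\,j}$ satisfy
\[
|\Delta_k(v)|\ge|v|-C/k,\qquad{\rm dist}(\Delta_k(v),W)\le C/k .
\]
By the mean ergodic theorem, $\Delta_k$ converges in $L^2$ to the orthogonal projection $\bar\Delta$ of $\Delta$ onto the $\phi_1$-invariant functions. Thus $|\bar\Delta(v)|\ge|v|$ and $\bar\Delta(v)\in W$ almost everywhere. Together with (\ref{upper}), this gives
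\[
\int|\Delta-\bar\Delta|^2\,dm=\int|\Delta|^2\,dm-\int|\bar\Delta|^2\,dm\le0 .
\]
So $\Delta=\bar\Delta$. Using (\ref{upper}) once more, we conclude that $\Delta(v)\in W$ and $|\Delta(v)|=|v|$ for almost every $v$.

By (\ref{diff}), $\Delta(v)=dB_x(v)+o(|v|)$ as $v\to0$ in $T_x$. Hence $dB_x$ is a linear isometry from $T_x$ onto $W$ for almost every $x$, and by continuity for every $x$. Therefore $B$ maps $Y$ into $W$, and it is a local isometry by the inverse function theorem and Proposition~\ref{C1}. Since $Y$ is complete, $B:Y\to W$ is a covering map, and so an isometry. Thus $X$ is the quotient of $\R^n$ by a discrete group of isometries acting freely.
\QED

A $\CBA(\kappa)$ space homeomorphic to a closed manifold is geodesically complete \cite[II.5.12]{BH}. So we obtain the following.

\begin{coro}\label{torus}
A $\CBA(\kappa)$ space without conjugate points which is homeomorphic to a torus is a flat torus.
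\end{coro}

\begin{coro}
Theorem~\ref{main} also holds when $\pi_1(X)$ is virtually solvable.
\end{coro}

\Pf The space $X$ is finite dimensional \cite{LN}, and its universal cover has unique geodesics by Proposition~\ref{CH}. For a compact, locally simply connected length space with these properties, every solvable subgroup of the fundamental group is a Bieberbach group \cite{Di}. So $\pi_1(X)$ has polynomial growth.
\QED

\begin{ex}
The other hypotheses of Theorem~\ref{main} cannot be dropped. Each of the following compact spaces is without conjugate points and is not a flat Riemannian manifold. A closed tubular neighborhood of the closed geodesic in a hyperbolic cylinder fails only geodesic completeness. The quotient by $\Z^2$ of a strictly convex, non-Euclidean normed plane fails only the curvature bound. A wedge of two circles fails only the growth condition.
\end{ex}

The curvature bound was needed even after the singularities were removed, to bound the mixed derivatives in Proposition~\ref{liouville}. Our method therefore does not settle the following.

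\begin{problem}\label{pcont}
Suppose a continuous Riemannian metric on a torus of dimension at least three has a uniquely geodesic universal cover. Must it be flat?
\end{problem}

\section{Positive Spherical Rank}\label{srank}

Following \cite[Section 12]{SS}, a $\CBA(1)$ space has \emph{positive spherical rank} if every geodesic of length $\pi$ has conjugate endpoints. The nonsymmetric example given there has branching geodesics, which left open the possibility of rigidity under a lower curvature bound. The next theorem rules this out.

\begin{theo}\label{flex}
Every closed connected smooth manifold $M$ of dimension at least two has a $C^1$ Riemannian metric which is $\CAT(1)$, has curvature at least $-1$ in the sense of Alexandrov, and for which every geodesic of length $\pi$ has symmetric conjugate endpoints.
\end{theo}

We first insert curvature along one geodesic. The logarithmic cutoff used here is a standard device. B\"ar and Hanke \cite{BaH} use it to construct metrics of constant curvature on open dense sets.

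\begin{lemma}\label{tube}
Let $g$ be a smooth metric on $M$ with $|\sec|<1$, let $\sigma:[-1,5]\to M$ be an embedded unit speed geodesic, and let $0<K<1$. There are smooth metrics $g_\delta$ with $|\sec|<1$, converging to $g$ in $C^1$, for which $\sigma$ is a unit speed geodesic and the curvature is $K$ near $\sigma([0,4])$.
\end{lemma}

\Pf Take Fermi coordinates $(t,z)$ along $\sigma$. Let $h$ be the metric of constant curvature $K$, written in its own Fermi coordinates. Both $g$ and $h$ agree with the Euclidean metric to first order along $z=0$. So $h-g=O(|z|^2)$ and $\partial(h-g)=O(|z|)$.

Choose smooth functions $\alpha,\beta:\R\to[0,1]$ such that $\alpha$ is supported in $(-1,5)$ and equals $1$ near $[0,4]$, while $\beta=0$ on $(-\infty,1]$ and $\beta=1$ on $[2,\infty)$. Put
\[
\chi=\alpha(t)\,\beta\!\left(\frac{\log|z|}{\log\delta}\right),\qquad g_\delta=g+\chi\,(h-g).
\]
The function $\chi$ extends smoothly over $z=0$ and is supported in $|z|\le\delta$. Moreover $|z|\,|\partial\chi|+|z|^2|\partial^2\chi|\to0$ uniformly as $\delta\to0$. Hence $g_\delta\to g$ in $C^1$, and
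\[
\partial^2g_\delta=(1-\chi)\,\partial^2g+\chi\,\partial^2h+o(1).
\]
On the support of $\chi$, all three metrics are Euclidean up to $o(1)$ in $C^1$. So $\sec_{g_\delta}=(1-\chi)\sec_g+\chi K+o(1)$ uniformly on all planes, and this lies in $(-1,1)$ for small $\delta$. Finally, $g_\delta$ has the same $1$-jet as $g$ along $\sigma$, and it equals $h$ near $\sigma([0,4])$.
\QED

\noindent{\bf Proof of Theorem~\ref{flex}:}
By scaling, choose a smooth metric $g_0$ with $|\sec|<1$ and injectivity radius greater than $10$. Let $\mathcal U$ be the set of smooth metrics with $|\sec|<1$ at $C^1$ distance less than $\epsilon$ from $g_0$. Its $C^1$ closure $\mathcal M$ is a complete metric space. By comparison with $g_0$ and compactness, we may fix $\epsilon$ so small that:
\begin{itemize}
\item[(a)] for $g\in\mathcal U$, all geodesics of length at most $7$ are embedded;
\item[(b)] for $g\in\mathcal M$, any two midpoints of a pair of points at distance $\pi$ are less than $1$ apart.
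\end{itemize}
By (a), metrics in $\mathcal U$ have no closed geodesics shorter than $2\pi$, so they are $\CAT(1)$ \cite[II.4.16]{BH}. Passing to limits, all metrics in $\mathcal M$ are $\CAT(1)$ and have curvature at least $-1$.

For $g\in\mathcal M$ and a nonzero vector $v$, let $\sigma_{g,v}$ be a unit speed $g$-geodesic in the direction $v$, obtained as a $C^1$ limit of geodesics of metrics in $\mathcal U$. Such a limit exists because the Christoffel symbols are uniformly bounded. Under a lower curvature bound, geodesics making a zero angle coincide. So $\sigma_{g,v}$ is unique, and by the same compactness it depends continuously on $(g,v)$. Every unit speed $g$-geodesic has this form, since a short initial segment is the limit of the minimizing geodesics with the same endpoints for the approximating metrics.

For $v\neq0$ and $j\ge2$, let $\mathcal W_{v,j}$ be the set of $g\in\mathcal M$ for which $\sigma_{g,v}$ is not minimizing on $[0,\pi+1/j]$. This set is open. To see that it is dense, take $g\in\mathcal U$ and apply Lemma~\ref{tube} to $\sigma_{g,v}$ with $\pi/\sqrt K<\pi+1/j$. For $g_\delta$, this geodesic has a Riemannian conjugate point at time $\pi/\sqrt K$, so $g_\delta\in\mathcal W_{v,j}$. By Baire's theorem, some $g$ lies in $\mathcal W_{v,j}$ for all $j$ and all $v$ in a countable dense set.

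Let $\sigma$ be a $g$-geodesic of length $\pi$ from $p$ to $q$. It is minimizing, since $g$ is $\CAT(1)$. By the choice of $g$, it is a limit of nonminimizing geodesics $\sigma_j$. Let $\tau_j\ne\sigma_j$ be minimizing geodesics with the same endpoints. After passing to a subsequence, $\tau_j$ converges to a minimizing geodesic $\tau$ from $p$ to $q$. If $\tau=\sigma$, then $p$ and $q$ are symmetric conjugate along $\sigma$.

Otherwise the midpoints of $\sigma$ and $\tau$ are distinct, and by (b) they are less than $1$ apart. By $\CAT(1)$ comparison, the segment between them stays within $\pi/2$ of both $p$ and $q$. So each point of this segment is the midpoint of a minimizing geodesic from $p$ to $q$. As the point approaches the midpoint of $\sigma$, we obtain geodesics distinct from $\sigma$ which converge to it. Again $p$ and $q$ are symmetric conjugate along $\sigma$.
\QED

This construction moves both endpoints of $\sigma$. The point $q$ is called \emph{one-sided conjugate} to $p$ if the geodesics in Definition~\ref{defconj}(i) can all be taken to start at $p$. Theorem~\ref{flex} does not address this stronger condition.

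\begin{problem}\label{pone}
Let $X$ be a compact, geodesically complete $\CBA(1)$ space with curvature bounded below. Suppose the endpoints of every geodesic of length $\pi$ are one-sided conjugate. Is $X$ locally symmetric?
\end{problem}

\begin{thebibliography}{SSW}
\bibitem[AB]{AB} S. Alexander and R. Bishop, \emph{The Hadamard--Cartan theorem in locally convex metric spaces}, Enseign. Math. 36 (1990), 309--320.
\bibitem[BB]{BB} W. Ballmann and M. Brin, \emph{Orbihedra of nonpositive curvature}, Publ. Math. IH\'ES 82 (1995), 169--209.
\bibitem[Ba]{Ba} V. Bangert, \emph{Geodesic rays, Busemann functions and monotone twist maps}, Calc. Var. 2 (1994), 49--63.
\bibitem[B\"aH]{BaH} C. B\"ar and B. Hanke, \emph{Local flexibility for open partial differential relations}, Comm. Pure Appl. Math. 75 (2022), 1377--1415.
\bibitem[BH]{BH} M. Bridson and A. Haefliger, \emph{Metric Spaces of Non-Positive Curvature}, Springer, 1999.
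\bibitem[BBI]{BBI} D. Burago, Yu. Burago and S. Ivanov, \emph{A Course in Metric Geometry}, Amer. Math. Soc., 2001.
\bibitem[BI]{BI} D. Burago and S. Ivanov, \emph{Riemannian tori without conjugate points are flat}, Geom. Funct. Anal. 4 (1994), 259--269.
\bibitem[Bu]{Bu} H. Busemann, \emph{The Geometry of Geodesics}, Academic Press, 1955.
\bibitem[CS]{CS} C. Croke and V. Schroeder, \emph{The fundamental group of compact manifolds without conjugate points}, Comment. Math. Helv. 61 (1986), 161--175.
\bibitem[Di]{Di} J. Dibble, \emph{Abelian subgroups of the fundamental group of a space with no conjugate points}, Groups Geom. Dyn. 15 (2021), 683--690.
\bibitem[Gr]{Gr} M. Gromov, \emph{Groups of polynomial growth and expanding maps}, Publ. Math. IH\'ES 53 (1981), 53--73.
\bibitem[Gu]{Gu} R. Gulliver, \emph{On the variety of manifolds without conjugate points}, Trans. Amer. Math. Soc. 210 (1975), 185--201.
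\bibitem[He]{He} J. Heber, \emph{On the geodesic flow of tori without conjugate points}, Math. Z. 216 (1994), 209--216.
\bibitem[Ho]{Ho} E. Hopf, \emph{Closed surfaces without conjugate points}, Proc. Nat. Acad. Sci. USA 34 (1948), 47--51.
\bibitem[Jo]{Jo} F. John, \emph{Extremum problems with inequalities as subsidiary conditions}, in Studies and Essays Presented to R. Courant, Interscience, 1948, 187--204.
\bibitem[KLP]{KLP} V. Kapovitch, A. Lytchak and A. Petrunin, \emph{Metric-measure boundary and geodesic flow on Alexandrov spaces}, J. Eur. Math. Soc. 23 (2021), 29--62.
\bibitem[Le1]{Le1} N. Lebedeva, \emph{On the exponential growth of spaces without conjugate points}, St. Petersburg Math. J. 15 (2004), 127--137.
\bibitem[Le2]{Le2} N. Lebedeva, \emph{On spaces of polynomial growth with no conjugate points}, St. Petersburg Math. J. 16 (2005), 341--348.
\bibitem[LN]{LN} A. Lytchak and K. Nagano, \emph{Geodesically complete spaces with an upper curvature bound}, Geom. Funct. Anal. 29 (2019), 295--342.
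\bibitem[OAI]{OAI} OpenAI, \emph{A three-manifold without conjugate points and without a nonpositively curved metric}, preprint, 2026, github.com/openai/math.
\bibitem[Ri]{Ri} W. Rinow, \emph{Die innere Geometrie der metrischen R\"aume}, Springer, 1961.
\bibitem[SS]{SS} K. Shankar and C. Sormani, \emph{Conjugate points in length spaces}, Adv. Math. 220 (2009), 791--830; arXiv:0709.2331.
\bibitem[SSW]{SSW} K. Shankar, R. Spatzier and B. Wilking, \emph{Spherical rank rigidity and Blaschke manifolds}, Duke Math. J. 128 (2005), 65--81.
\end{thebibliography}
\end{document}
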